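# Smooth free boundaries in the obstacle problem on Carnot groups of any step and for all Hörmander operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Caffarelli's dichotomy for the obstacle problem for every Hörmander operator with smooth coefficients, with or without drift. At each free boundary point, either all blow-ups are quadratic polynomials in one time direction, or the free boundary is locally a non-characteristic $C^\infty$ hypersurface. On a Carnot group of any step, the free boundary is therefore smooth near every point where the contact set has positive upper density. We also show that on such a group it has locally finite Hausdorff measure of codimension one.

## 1. Introduction

Let $X_0,\dots,X_m$, $m\ge1$, be smooth real vector fields on an open set $\Omega\subset\mathbb R^n$. Assume that they and their iterated brackets span $\mathbb R^n$ at every point. Let $c,f\in C^\infty(\Omega)$ with $f>0$, and put
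$$L=\sum_{i=1}^mX_i^2+X_0+c .$$
We study continuous distributional solutions of
$$u\ge0,\qquad Lu=f\chi_{\{u>0\}},\tag{1.1}$$
and the free boundary $\Gamma=\Omega\cap\partial\{u>0\}$.

### Previous results

For the Laplacian, Caffarelli [C77] and Kinderlehrer–Nirenberg [KiN] proved that $\Gamma$ is smooth near points where the contact set $\{u=0\}$ has positive density. For the heat operator see [C77, CPS]. For degenerate operators, the best results I know are the following.

* **Carnot groups.** Optimal regularity of $u$ is known in every step (Danielli–Garofalo–Salsa [DGS]; see also Magnani–Minne [MM]). Regularity of $\Gamma$ is known only in step two. There Danielli, Garofalo and Petrosyan [DGP] proved in 2007 that $\Gamma$ is $C^{1,\alpha}$ under a thickness condition. Finiteness of the codimension-one Hausdorff measure of $\Gamma$ was announced in [BG], but that preprint was withdrawn.
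* **Kolmogorov operators.** Optimal intrinsic regularity of $u$ is due to Frentz–Nyström–Pascucci–Polidoro [FNPP]. For the model operator with $f=1$, Bowman [Bow] classified blow-ups, and Nyström [Nys] proved intrinsic $C^{1,\alpha}$ regularity at regular points. For one diffusive variable, and assuming a cone estimate on $u$, Jeon, Kim and Oh [JKO] proved Euclidean $C^{1,\alpha}$ regularity.

This leaves open the regularity of $\Gamma$ on Carnot groups of step at least three, and for general Hörmander operators. We settle both cases. As far as I know, $C^\infty$ regularity is new even on the Heisenberg group and for the Kolmogorov operator.

### New results

For $p\in\Gamma$ and $(x,t)\in\mathbb R^m\times\mathbb R$ put
$$U_{p,r}(x,t)=\frac{1}{f(p)r^2}\,u\Big(\exp\Big(r\sum_{i=1}^m x_iX_i+r^2tX_0\Big)p\Big),$$
where $\exp$ is the time-one flow. Let $\vartheta(p,r)$ be the proportion, in Lebesgue measure, of $\{|x|<1,\ 0<t<1\}$ on which $U_{p,r}=0$.

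**Theorem A.** *Let $u$ solve (1.1) and let $p\in\Gamma$. Every sequence $r_j\to0$ has a subsequence along which $U_{p,r_j}$ converges locally uniformly to a solution of*
$$v\ge0,\qquad \Delta_xv+\partial_tv=\chi_{\{v>0\}}\quad\text{in }\mathbb R^{m+1}.\tag{1.2}$$
*Exactly one of the following holds.*

**(R)** *Near $p$ we have $u=\frac12(\phi^+)^2$, where $\phi\in C^\infty$ and $\sum_{i\ge1}(X_i\phi)^2=f$ on $\{\phi=0\}$. In particular $\Gamma$ is a non-characteristic $C^\infty$ hypersurface near $p$. Moreover $\vartheta(p,r)\to\frac12$ as $r\to0$.*

**(S)** *Every limit $v$ coincides on $\{t\ge0\}$ with a polynomial*
$$\tfrac12\,x\cdot Sx+\mu t,\qquad S\ge0,\quad\mu\ge0,\quad\operatorname{tr}S+\mu=1.\tag{1.3}$$
*Moreover $\vartheta(p,r)\to0$ as $r\to0$.*

We assume no group structure, constant rank or monotonicity. The solution $v=t^+$ of (1.2) shows why $\vartheta$ is measured on one side in $t$. We do not claim that the limit in (S) is unique.

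**Theorem B.** *Let $L=\Delta_H$ be a sub-Laplacian on a Carnot group of any step, with homogeneous dimension $Q$ and Carnot–Carathéodory balls $B(p,r)$. Let $u$ solve (1.1).*

1. *At every $p\in\Gamma$, the ratio $|\{u=0\}\cap B(p,r)|/|B(p,r)|$ tends to $0$ or to $\frac12$. In the second case (R) holds.*
2. *$\Gamma$ has locally finite $(Q-1)$-dimensional Hausdorff measure for the Carnot–Carathéodory distance.*

**Corollary C.** *In Theorem A, suppose that $\{u=0\}$ contains a truncated open Euclidean cone with vertex $p$ and axis in the span of $X_1(p),\dots,X_m(p)$. Then (R) holds.*

As by-products, the regular free boundaries of [Bow, Nys] are $C^\infty$ in every dimension, since a half-space blow-up excludes (S). By Corollary C, so are the Lipschitz free boundaries of [JKO, Theorem 1.1], including the exercise boundary of the American Asian option in [JKO, Corollary 1.2].

### Method

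The starting point is the key observation of [JKO]. Euclidean Lipschitz regularity becomes flatness at the intrinsic scale, and blow-ups can then be identified by a Liouville theorem that uses only hypoellipticity and dilations.

In [JKO] the Lipschitz bound comes from a hypothesis. We prove such a bound for global solutions in the top layer of a nilpotent group. Scaling then removes that layer, as in [Bow] for the Kolmogorov group, and we iterate (Section 5). We also reverse the observation: intrinsic flatness of every order implies Euclidean smoothness (Sections 7 and 8). No boundary Harnack inequality is needed.

The improvement of flatness is a compactness argument in the spirit of De Silva [DS]. Its polynomial corrections are modelled on those used for linear problems by De Silva–Savin [DSS] and Banerjee–Garofalo–Munive [BGM].

## 2. Notation and quoted results

Give $X_0$ the weight $d_0=2$ and $X_1,\dots,X_m$ the weight $d_i=1$. Weights add under brackets. Fix $\bar p\in\Gamma$ and $s\ge2$ such that the brackets of weight at most $s$ span at $\bar p$.

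Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ be the free Lie algebra on generators $Y_0,\dots,Y_m$ with these weights, modulo brackets of weight greater than $s$. Choose a basis of iterated brackets $Y_\alpha$, of weights $d_\alpha$, that contains the generators. We regard the $Y_\alpha$ as left-invariant fields on $G=\exp\mathfrak g$.

Identify $G$ with $\mathbb R^N$ by exponential coordinates $\xi=(x,t,y)$, where $x_i$ corresponds to $Y_i$ and $t$ to $Y_0$. The functions $x_i$ and $t$ are group homomorphisms. Put
$$\delta_r\xi=(r^{d_\alpha}\xi_\alpha)_\alpha,\qquad \|\xi\|=\max_\alpha|\xi_\alpha|^{1/d_\alpha},\qquad B_r=\{\|\xi\|<r\},\qquad Q_0=\sum_\alpha d_\alpha\ge3 .$$
The Euclidean norm is $|\xi|$. The operator $\mathcal L=\sum_{i\ge1}Y_i^2+Y_0$ is homogeneous of degree two. It acts as $\Delta_x+\partial_t$ on functions of $(x,t)$.

Let $\mathcal P_k$ be the space of polynomials of weighted degree at most $k$. Let $|P|_*$ be the sum of the absolute values of the coefficients of $P$.

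**(F1) Lifting and approximation** ([RS]; see [BBP] for a detailed proof with drift). There are smooth fields $\tilde X_i$ near $(\bar p,0)\in\mathbb R^n\times\mathbb R^{N-n}$ that project onto the $X_i$, a compact neighborhood $K$ of $(\bar p,0)$, and $r_*>0$, with the following properties. For $p\in K$, the map
$$E_p(\xi)=\exp\Big(\sum_\alpha\xi_\alpha\tilde X_\alpha\Big)p$$
is a diffeomorphism from a neighborhood of $\overline B_{r_*}$ onto a neighborhood of $p$, depending smoothly on $p$. With $F_{p,r}=E_p\circ\delta_r$,
$$X_i^{p,r}:=r^{d_i}F_{p,r}^*\tilde X_i\longrightarrow Y_i\quad\text{in }C^\infty_{\rm loc}(G)\text{ as }r\to0,\text{ uniformly in }p\in K.$$

We regard $u,f,c$ as functions on the lifted space. There (1.1) still holds, and $U_{p,r}$ is unchanged. We work in the lifted space and drop the tildes until the proof of Theorem A. Put
$$A_{p,r}=\sum_{i\ge1}(X_i^{p,r})^2+X_0^{p,r},\qquad L_{p,r}=A_{p,r}+r^2c\circ F_{p,r},\qquad A_{p,0}=L_{p,0}=\mathcal L,$$
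$$u_{p,r}=\frac{u\circ F_{p,r}}{f(p)r^2},\qquad f_{p,r}=\frac{f\circ F_{p,r}}{f(p)} .$$
Then $L_{p,r}u_{p,r}=f_{p,r}\chi_{\{u_{p,r}>0\}}$ and $U_{p,r}(x,t)=u_{p,r}(x,t,0)$.

When we work in a bounded region of $G$, "small $r$" means that the following hold on a Euclidean ball containing its closure. The brackets $X^{p,r}_\alpha$ form a basis, uniformly in $p$ and $r$, and for all unit vectors $e\in\mathbb R^m$,
$$\sum_{i\ge1}\big(X_i^{p,r}(e\cdot x)\big)^2\ge\tfrac12,\qquad |A_{p,r}(e\cdot x)|\le\tfrac14 .\tag{2.1}$$

**(F2) Uniform hypoellipticity** ([Hör]; for uniformity in parameters see [CHT, Appendix B]). For small $r\ge0$ the operators $A_{p,r}$ and $L_{p,r}$ are hypoelliptic. For open sets $D'\Subset D$ in the given region and $k\in\mathbb N$, there are $C,k'$ independent of $p,r$ such that
$$\|w\|_{C^k(D')}\le C\big(\|w\|_{L^\infty(D)}+\|L_{p,r}w\|_{C^{k'}(D)}\big).$$
The same holds for $A_{p,r}$.

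**(F3)** ([Fol, Theorem 2.1]). The adjoint $\mathcal L^*$ has a fundamental solution $\Phi$ with pole at $0$. It is smooth away from $0$ and homogeneous of degree $2-Q_0$.

**(F4)** ([Bon]). If a smooth solution of $\mathcal Lw=0$ in an open set attains its maximum, then the maximum propagates along integral curves of $\pm Y_1,\dots,\pm Y_m$ in that set.

**(F5) The classical parabolic problem** ([Wei], [CPS], with time reversed). Let $v$ solve (1.2) with $v\le C(|x|^2+|t|)$. Put $v_\lambda=\lambda^{-2}v(\lambda x,\lambda^2t)$ and
$$W(v)=\int_1^4\!\!\int_{\mathbb R^m}\Big(|\nabla_x v|^2+2v-\frac{v^2}t\Big)t^{-m/2}e^{-|x|^2/4t}\,dx\,dt .$$
Then $W(v_\lambda)$ is nondecreasing in $\lambda$. If it is constant, then on $\{t\ge0\}$ the function $v$ is zero, a *half-space solution* $\frac12((e\cdot x)^+)^2$ with $|e|=1$, or a polynomial (1.3). All polynomials (1.3) have the same energy $W$.

Finally, the left mollifications $w_j=\int\varphi_j(\eta)w(\eta\,\cdot)\,d\eta$ commute with left-invariant operators. Apply $\mathcal L$ to $(w_j^2+\varepsilon^2)^{1/2}$, and let $j\to\infty$ and then $\varepsilon\to0$. This gives Kato's inequality
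$$\mathcal L|w|\ge(\operatorname{sgn}w)\,\mathcal Lw\qquad\text{for continuous $w$ with }\mathcal Lw\in L^\infty_{\rm loc}.\tag{2.2}$$

## 3. Three elementary lemmas

**Lemma 3.1.** *Let $D\subset G$ be bounded and open, and let $A=A_{p,r}$ with $r\ge0$ small.*

(a) *The continuous functions with $|w|+|Aw|\le1$ in $D$ are equicontinuous on compact subsets of $D$, uniformly in $p$ and $r$.*

(b) *If $w$ is continuous, $Aw\in L^\infty(D)$ and $Aw\ge1$, then $w$ has no local maximum in $D$.*

*Proof.* Work in a Euclidean ball containing $D$. Fix $\sigma$ in the range of $x_1$, and $\gamma>0$. Define $\Psi=\Psi(x_1)$ by
$$\Psi'(\sigma+\tau)=-2\operatorname{sgn}(\tau)\min(|\tau|,\gamma)\,e^{|\tau|},$$
with the additive constant chosen so that $0\le\Psi\le C\gamma$ on the ball. Let $\chi$ be the indicator of the slab $\{|x_1-\sigma|<\gamma\}$. Then $\Psi''\le-2\chi-|\Psi'|$, so (2.1) gives $(A+\varepsilon\Delta)\Psi\le-\chi$ for all $\varepsilon>0$.

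If $|g|\le\chi$, the strong solution of the elliptic equation $(A+\varepsilon\Delta)z=g$ with zero boundary values therefore satisfies $|z|\le\Psi$. A weak-$*$ limit as $\varepsilon\to0$ gives
$$Az=g,\qquad |z|\le C\gamma .\tag{3.1}$$
Taking the slab to contain the ball, we can solve $Az=g$ with $\|z\|_\infty\le C\|g\|_\infty$ for every bounded $g$.

(a) Let $\xi_0\in D$. Use (3.1) with $\sigma=x_1(\xi_0)$ and $g=\chi Aw$, extended by zero. Then $A(w-z)=0$ in the intersection of $D$ with the slab. By (F2),
$$|w(\xi)-w(\xi_0)|\le C\gamma+C(\xi_0,\gamma)|\xi-\xi_0|.$$
Since $\gamma$ is arbitrary, (a) follows.

(b) Suppose $w$ has a local maximum at $\xi_0$. After subtracting $|\xi-\xi_0|^4$, the maximum is strict and $g=Aw\ge\frac12$ in a small ball around $\xi_0$. In that ball take smooth, uniformly bounded $g_j\ge\frac12$ with $g_j\to g$ a.e., and uniformly bounded solutions of $Az_j=g_j$.

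The $z_j$ are smooth. By (a), a subsequence converges locally uniformly to some $z$ with $Az=g$, and $w-z$ is smooth by hypoellipticity. The smooth functions $w_j=z_j+(w-z)$ converge locally uniformly to $w$, so they have local maxima for large $j$. This contradicts $Aw_j=g_j>0$. ∎

**Lemma 3.2 (nondegeneracy).** *Let an operator of the form $L$ have coefficients bounded by $M$ on a closed Euclidean ball with center $z$ and radius $\tau\le1$. Let $v\ge0$ be continuous on the ball, and smooth with $Lv\ge1/M$ in $\{v>0\}$. If $z\in\overline{\{v>0\}}$, then $\max v\ge c_0\tau^2$ on the ball, where $c_0>0$ depends only on $M$ and the dimension.*

*Proof.* Suppose not, and take $z'$ close to $z$ with $v(z')>0$. Then $v-c_0|\cdot-z'|^2$ has a positive interior maximum. At that point $(L-c)(v-c_0|\cdot-z'|^2)\ge1/M-Cc_0>0$ if $c_0$ is small, a contradiction. ∎

For $Z\in\mathfrak g$ write $D_\tau g(\xi)=g(\exp(\tau Z)\xi)-g(\xi)$. The next lemma is the standard device of [CC, §5.3].

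**Lemma 3.3.** *Let $\theta\in(0,1)$ be irrational and $J=\lceil1/\theta\rceil$. Let $\|\cdot\|_0\le\dots\le\|\cdot\|_J$ be seminorms. Suppose that for $0<\tau\le\tau_0$ and $j<J$,*
$$\|D_\tau g\|_J\le\Lambda,\qquad\|D_\tau^2g\|_j\le C\tau^\theta\big(\|D_\tau g\|_{j+1}+\Lambda\tau\big).$$
*Then $\|D_\tau g\|_0\le C'\Lambda\tau$ for $0<\tau\le\tau_0$, where $C'=C'(C,\theta,\tau_0)$.*

*Proof.* Suppose $\|D_\tau g\|_{j+1}\le C\Lambda\tau^\gamma$ with $0\le\gamma<1$ a multiple of $\theta$. Since $2D_\tau=D_{2\tau}-D_\tau^2$, the function $a(\tau)=\|D_\tau g\|_j/\tau$ satisfies $a(\tau)\le a(2\tau)+C\Lambda\tau^{\gamma+\theta-1}$. Summing over dyadic scales gives $\|D_\tau g\|_j\le C\Lambda\tau^{\min(\gamma+\theta,1)}$. Start with $\gamma=0$ and repeat $J$ times. ∎

## 4. Quadratic growth and blow-ups

**Lemma 4.1.** *There is $C$ such that $\sup_{B_r}u\circ E_p\le C(u(p)+r^2)$ for all $p\in K$ and $r\le r_*$.*

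*Proof.* Suppose that the ratio of $\sup_{B_r}u\circ E_p$ to $u(p)+r^2$ tends to infinity along $(p_j,r_j)$. We may assume that $r_j$ maximizes the ratio at $p_j$ over $[r_j,r_*]$. Since $u$ is locally bounded, $r_j\to0$. Put
$$S_j=\sup_{B_{r_j}}u\circ E_{p_j},\qquad h_j=S_j^{-1}\,u\circ F_{p_j,r_j}.$$
Then $\sup_{B_1}h_j=1$, and $\sup_{B_R}h_j\le R^2$ for $1\le R\le r_*/r_j$. Also $h_j(0)\to0$ and $|L_{p_j,r_j}h_j|\le Cr_j^2/S_j\to0$. By Lemma 3.1(a), a subsequence converges locally uniformly to a nonconstant $h\ge0$ with $\mathcal Lh=0$ and $\sup_{B_R}h\le R^2$ for $R\ge1$.

We now argue as in [JKO, Lemma 2.2]. Applying (F2) to $h\circ\delta_R$ gives $|\partial^\beta h|\le CR^{2-d(\beta)}$ on $B_{R/2}$, where $d(\beta)=\sum\beta_\alpha d_\alpha$. Hence $h\in\mathcal P_2$. It is affine in the variables of weight two and nonnegative, so it does not depend on them. Thus $h$ is a nonnegative harmonic function of $x$, hence constant. This is a contradiction. ∎

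Call a continuous $v\ge0$ on $G$ a *global solution* if $\mathcal Lv=\chi_{\{v>0\}}$ and, for some $C_0$,
$$v(\xi\eta)\le C_0\big(v(\xi)+\|\eta\|^2\big)\qquad\text{for all }\xi,\eta\in G.\tag{4.1}$$

**Lemma 4.2.** *Let $p\in\Gamma\cap\operatorname{int}K$ and $r_j\to0$. A subsequence of $u_{p,r_j}$ converges locally uniformly. Every such limit $v$, called a blow-up at $p$, is a global solution with $v(0)=0$ and $v\not\equiv0$. The constant $C_0$ does not depend on the sequence.*

*Proof.* Lemmas 4.1 and 3.1(a) give compactness, and Lemma 3.2 gives $v\not\equiv0$. Lemma 4.1 at the point $F_{p,r}(\xi)$ says that
$$u_{p,r}\Big(\exp\Big(\sum_\alpha\eta_\alpha X_\alpha^{p,r}\Big)\xi\Big)\le C_0\big(u_{p,r}(\xi)+\|\eta\|^2\big).$$
By (F1) the argument on the left tends to $\xi\eta$. This proves (4.1).

The distribution $\mathcal Lv$ is a bounded function. It equals $1$ on $\{v>0\}$ and $0$ in the interior of $\{v=0\}$. It remains to show that $\partial\{v>0\}$ has measure zero.

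Let $\xi\in\partial\{v>0\}$ and $\rho>0$. Lemma 3.2, applied to $\rho^{-2}v(\xi\delta_\rho\,\cdot)$, gives $\xi'\in\xi\overline B_\rho$ with $v(\xi')\ge c_0\rho^2$. By (4.1), $v>0$ on $\xi'B_{c_1\rho}$ for a fixed $c_1>0$. So $\partial\{v>0\}$ has no density point. It is null by Lebesgue's theorem in the doubling space $G$. ∎

## 5. Global solutions are Euclidean

**Proposition 5.1.** *Every global solution depends only on $(x,t)$.*

*Proof.* Let $Z$ be, up to sign, a basis vector of the top layer $\mathfrak g_s$. It is central, so $D_\tau$ is an ordinary difference in one coordinate.

*Step 1: a Euclidean Lipschitz bound.* We claim that there are $C,R_0$, depending only on $G$, such that every global solution satisfies
$$\sup_{B_1}|D_\tau v|\le C\tau\sup_{B_{R_0}}v\qquad(0<\tau\le1).\tag{5.1}$$

First, $\Phi\le0$. Indeed, for $0\le g\in C_c^\infty$ the function $\int g(\eta)\Phi(\eta^{-1}\,\cdot)\,d\eta$ is an $\mathcal L^*$-subsolution that tends to $0$ at infinity. It is nonpositive by the weak maximum principle.

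Let $\kappa=\zeta\Phi\le0$, where $\zeta\ge0$ is a cutoff equal to $1$ near $0$. Then $\mathcal L^*\kappa$ is the Dirac mass at $0$ minus a function $\psi\in C_c^\infty$. So for smooth $g$,
$$g(\xi)=\int g(\xi\eta)\psi(\eta)\,d\eta+\int(\mathcal Lg)(\xi\eta)\kappa(\eta)\,d\eta .\tag{5.2}$$
We have $|\kappa|\le C\|\eta\|^{2-Q_0}$ and $|Z\kappa|\le C\|\eta\|^{2-Q_0-s}$. Splitting the integral at $\|\eta\|=\rho:=2\tau^{1/s}$ gives
$$\|D_{\pm\tau}\kappa\|_{L^1}\le C(\rho^2+\tau\rho^{1-s})\le C\tau^{1/s}.$$
Since $Z$ is central, a difference in $\xi$ in (5.2) can be moved onto the kernels. By mollification we get, for continuous $g$, for $R\ge1$ and for some $R'=R'(R)>R$,
$$\|D_\tau g\|_{L^1(B_R)}\le C_R\tau^{1/s}\big(\|g\|_{L^1(B_{R'})}+\|\mathcal Lg\|_{L^1(B_{R'})}\big)\quad\text{if }\mathcal Lg\in L^\infty_{\rm loc},\tag{5.3}$$
$$\sup_{B_R}g\le C_R\|g\|_{L^1(B_{R'})}\quad\text{if }\mathcal Lg\ge0.\tag{5.4}$$

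Let $w=D_\tau v$. Then $\mathcal Lw=D_\tau\chi_{\{v>0\}}$ is nonnegative where $w>0$, nonpositive where $w<0$, and zero where $w=0$. By (2.2),
$$\mathcal L|w|\ge|\mathcal Lw| .$$
Testing with a cutoff gives $\|\mathcal Lw\|_{L^1(B_R)}\le C_R\|w\|_{L^1(B_{2R})}$. (In the Euclidean case, estimates of this kind go back to [BK].) Inserting this in (5.3), we obtain
$$\|D_\tau^2v\|_{L^1(B_R)}\le C_R\tau^{1/s}\|D_\tau v\|_{L^1(B_{2R'})}.$$
Lemma 3.3, with an irrational $\theta<1/s$, gives $\|D_\tau v\|_{L^1(B_R)}\le C_R\tau\sup_{B_{R''}}v$ for some $R''=R''(R)$. Now (5.4) with $g=|w|$ proves (5.1).

*Step 2: layers of weight at least three.* Apply (5.1) to $R^{-2}v\circ\delta_R$, which is bounded on $B_{R_0}$ uniformly in $R\ge1$. We get
$$\sup_{B_R}|D_\tau v|\le C\tau R^{2-s}.\tag{5.5}$$
If $s\ge3$, letting $R\to\infty$ shows that $v$ is invariant under $\exp\mathfrak g_s$. It is then a global solution on the quotient, which is the group of Section 2 with $s-1$ in place of $s$. By induction we may assume $s=2$.

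*Step 3: weight two.* This step is modelled on the treatment of the second layer in [DGP]. Now $G=G'\times\mathbb R_t$, where $G'$ is generated by $Y_1,\dots,Y_m$. Let $Z=[Y_i,Y_j]$ with $1\le i,j\le m$ and $i\ne j$. By (5.5), $M=\sup_{\{v>0\}}Zv$ is finite. Suppose $M>0$.

Take $\xi_l\in\{v>0\}$ with $Zv(\xi_l)\to M$, and put $\rho_l=v(\xi_l)^{1/2}$. By (4.1) and Lemma 3.1(a), a subsequence of $\rho_l^{-2}v(\xi_l\delta_{\rho_l}\,\cdot)$ converges locally uniformly to some $V$. This limit satisfies (4.1) and $V(0)=1$. By (F2) the convergence is smooth in $\{V>0\}$. In that set $\mathcal L(ZV)=0$ and $ZV\le M=ZV(0)$.

By (F4) and Chow's connectivity theorem, $ZV=M$ on the component of $0$ in $\{V>0\}\cap\{t=0\}$. Hence, for $\eta\in G'$ near $0$,
$$V(\eta\exp(-\tau Z))=V(\eta)-M\tau\qquad\text{for }0\le\tau\le V(\eta)/M.\tag{5.6}$$
Near $0$, the set $\Sigma=\{\eta\in G':V(\eta)=1\}$ is a smooth hypersurface of $G'$ transversal to $Z$. For $\eta\in\Sigma$ put $\eta'=\eta\exp(-Z/M)$, so that $V(\eta')=0$.

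Suppose $Y_kV(\eta)\ne0$ for some $k\ge1$. For small $\sigma$ of the appropriate sign, (5.6) and the centrality of $Z$ give
$$V(\eta'\exp\sigma Y_k)=V(\eta\exp\sigma Y_k)-1\ge c_1|\sigma| .$$
But (4.1) bounds the left side by $C_0\sigma^2$. So $Y_1,\dots,Y_m$ are all tangent to $\Sigma$, and hence so is $Z$. This is a contradiction.

Thus $Zv\le0$ in $\{v>0\}$. Exchanging $i$ and $j$ gives $Zv=0$ there. By continuity, $v$ is constant along the lines in direction $Z$. ∎

Call $p\in\Gamma\cap\operatorname{int}K$ *flat* if some blow-up at $p$ is a half-space solution.

**Proposition 5.2.** *If $p$ is not flat, then every blow-up at $p$ equals a polynomial (1.3) on $\{t\ge0\}$.*

*Proof.* The set $\mathcal B$ of blow-ups at $p$ is compact for locally uniform convergence and invariant under $v\mapsto v_\lambda$. By Lemma 4.2 and Proposition 5.1, its elements are nonzero solutions of (1.2) with a common bound $C(|x|^2+|t|)$. By interior estimates for the heat equation, $W$ is continuous on $\mathcal B$.

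Two solutions of (1.2) of polynomial growth that agree for $t\ge0$ agree everywhere. Indeed, $(\Delta+\partial_t)|v_1-v_2|\ge0$ by (2.2), and the maximum principle for the Cauchy problem applies. Hence no element of $\mathcal B$ is zero or a half-space solution on $\{t\ge0\}$.

Let $v\in\mathcal B$. Let $v^0,v^\infty\in\mathcal B$ be limits of $v_\lambda$ along sequences $\lambda\to0$ and $\lambda\to\infty$. By monotonicity, $W(v^0_\lambda)$ and $W(v_\lambda^\infty)$ are constant in $\lambda$. By (F5), both limits are polynomials (1.3) on $\{t\ge0\}$, so $W(v^0)=W(v^\infty)$. Therefore $W(v_\lambda)$ is constant, and (F5) applies to $v$ itself. ∎

## 6. The linear problem in a half-space

Fix a unit vector $e\in\mathbb R^m$ and an integer $k\ge1$. Put $\ell(\xi)=e\cdot x$, and identify $e$ with $(e,0,0)$. Constants may depend on $e$ and $k$.

**Lemma 6.1.** *Let $A=A_{p,r}$ with $r\ge0$ small. Let $w$ be continuous with $|w|\le1$ on $\{|\xi-\xi_0|\le\tau\}\subset B_1$, and zero where $\ell\le\ell(\xi_0)$. Suppose that $Aw\in L^\infty_{\rm loc}$ and $(\operatorname{sgn}w)Aw\ge-1$ in the open half-ball where $\ell>\ell(\xi_0)$. Then $|w(\xi_0+\sigma e)|\le C_\tau\sigma$ for $0\le\sigma\le\tau$.*

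*Proof.* Let $\Psi=\tau^{-2}|\xi-\xi_0|^2+M\big(1-\exp(\ell(\xi_0)-\ell)\big)$. By (2.1), $A\Psi\le-2$ in the half-ball if $M=M(\tau)$ is large. Also $\Psi\ge|w|$ on its boundary. By Lemma 3.1(b), neither $w-\Psi$ nor $-w-\Psi$ has a positive interior maximum. So $|w|\le\Psi$. ∎

Write $\xi=\xi'\exp(\sigma\sum e_iY_i)$, with $\ell(\xi')=0$ and $\sigma=\ell(\xi)$. This change of coordinates is polynomial, has a polynomial inverse, and commutes with dilations. Completing $e$ to an orthonormal basis of $\mathbb R^m$, we find
$$\mathcal L=\partial_\sigma^2+\mathcal T,\tag{6.1}$$
where $\mathcal T$ has polynomial coefficients and contains only derivatives in $\xi'$.

**Lemma 6.2.** *The map $q\mapsto\mathcal L(\ell q)$ sends $\mathcal P_k$ onto $\mathcal P_{k-1}$.*

*Proof.* Let $I:\mathcal P_{k-1}\to\ell\,\mathcal P_k$ be double integration in $\sigma$ from $0$. Then $\mathcal LI=1+\mathcal TI$. The operator $\mathcal TI$ preserves $\mathcal P_{k-1}$ and raises the order of vanishing in $\sigma$, so it is nilpotent. Hence $\mathcal LI$ is invertible. ∎

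For open $D\subset B_1$, let $\mathcal H(D)$ consist of the bounded continuous functions on $D$ that vanish on $\{\ell\le0\}$ and solve $\mathcal Lh=0$ on $\{\ell>0\}$. The next lemma is a case of non-characteristic boundary regularity [KoN, Der]. We include a proof for this class of solutions.

**Lemma 6.3.** *If $h\in\mathcal H(B_1)$ and $|h|\le1$, there is $q\in\mathcal P_k$ with*
$$|q|_*\le C,\qquad\mathcal L(\ell q)=0,\qquad|h-\ell^+q|\le C\|\xi\|^{k+2}\quad\text{in }B_{1}.$$

*Proof.* Let $g\in\mathcal H(D)$ and $D'\Subset D$. Lemma 6.1 gives
$$|g|\le C\ell^+\sup_D|g|\quad\text{in }D'.\tag{6.2}$$
For $\xi\in D'$ with $d=\ell(\xi)>0$, apply (F2) to $g(\xi\delta_{c_1d}\,\cdot)$ with $c_1$ small. This gives $|\nabla g(\xi)|\le Cd^{-s}\sup_D|g|$.

For two points at small Euclidean distance $\lambda$, use (6.2) if one of them has $\ell\le\lambda^{1/(s+1)}$, and use the gradient bound otherwise. We obtain the Euclidean Hölder estimate
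$$\|g\|_{C^{1/(s+1)}(D')}\le C\sup_D|g|.\tag{6.3}$$

Let $Z\in\mathfrak g$ with $\ell(Z)=0$. Left translation by $\exp(\tau Z)$ preserves $\ell$ and $\mathcal L$. So $D_\tau g$ belongs to the class $\mathcal H$ on a slightly smaller set, and (6.3) applies to it. Lemma 3.3, with supremum norms on nested sets, gives $|D_\tau g|\le C\tau\sup_D|g|$ locally. By (6.2) this improves to $|D_\tau g|\le C\tau\ell^+\sup_D|g|$. Therefore the right-invariant derivative $\lim_{\tau\to0}D_\tau g/\tau$ belongs to $\mathcal H(D')$ and is bounded by $C\sup_D|g|$.

These right-invariant fields span the tangent spaces of the level sets of $\ell$. By iteration, all derivatives $\partial_{\xi'}^\beta h$ are bounded near $0$ in $\{\sigma>0\}$, with bounds independent of $h$. Equation (6.1) then bounds $\partial_\sigma^2\partial^\beta_{\xi'}h$. Interpolation bounds $\partial_\sigma\partial_{\xi'}^\beta h$, and differentiating the equation bounds all other derivatives.

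So $h$ is smooth up to $\{\ell=0\}$ from the positive side, and vanishes there. Its Taylor polynomial at $0$ of weighted degree $k+1$ has the form $\ell q$, with remainder $O(\|\xi\|^{k+2})$. Since $\mathcal L$ is homogeneous, $\mathcal L(\ell q)=0$. ∎

## 7. Improvement of flatness to every order

For $P\in\mathcal P_k$ define the residual
$$\mathcal R_{p,r}(P)=L_{p,r}(P^2/2)-f_{p,r}.$$

**Lemma 7.1.** *For every $\sigma>0$ there is $\omega>0$ with the following property. Let $p\in K$, $0<r,\varepsilon\le\omega$, and $P\in\mathcal P_k$ with $|P-\ell|_*\le\omega$. Suppose that*
$$|u_{p,r}-\tfrac12(P^+)^2|\le\varepsilon,\qquad|\mathcal R_{p,r}(P)|\le\omega\varepsilon\qquad\text{in }B_1.$$
*Then there is $q\in\mathcal P_k$ with $|q|_*\le C$, $\mathcal L(\ell q)=0$ and*
$$|u_{p,r}-\tfrac12(P^+)^2-\varepsilon\ell^+q|\le\varepsilon\big(\sigma+C\|\xi\|^{k+2}\big)\quad\text{in }B_{1/2}.$$
*Here $C$ is the constant of Lemma 6.3.*

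*Proof.* Suppose the statement fails along a sequence with $\omega_j\to0$. Write $u_j,L_j,A_j,f_j,P_j,\mathcal R_j$ for the corresponding objects, and put
$$w_j=\big(u_j-\tfrac12(P_j^+)^2\big)/\varepsilon_j,\qquad |w_j|\le1.$$
Since $(P_j^+)^2\in C^{1,1}$,
$$\varepsilon_jL_jw_j=f_j\big(\chi_{\{u_j>0\}}-\chi_{\{P_j>0\}}\big)-\mathcal R_j\chi_{\{P_j>0\}}.\tag{7.1}$$
The first term on the right is nonnegative where $w_j>0$ and nonpositive where $w_j<0$. The zero-order coefficient of $L_j$ tends to zero. So $(\operatorname{sgn}w_j)A_jw_j\ge-1$ for large $j$.

We have $u_j\to\frac12(\ell^+)^2$ uniformly. By Lemma 3.2, $u_j$ vanishes on any given compact subset of $B_1\cap\{\ell<0\}$ for large $j$, and then so does $w_j$. Apply Lemma 6.1 at points of $\{\ell=-\lambda\}$. For $D\Subset B_1$ and small $\lambda>0$ it gives
$$|w_j|\le C_D(\ell+\lambda)^+\quad\text{in }D,\text{ for all large }j.\tag{7.2}$$

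On a compact subset of $B_1\cap\{\ell>0\}$, both $u_j$ and $P_j$ are eventually positive. There $|L_jw_j|\le\omega_j$ by (7.1). By Lemma 3.1(a) and (7.2), a subsequence of $w_j$ converges locally uniformly in $B_1$ to some $h\in\mathcal H(B_1)$ with $|h|\le1$. The polynomial $q$ of Lemma 6.3 satisfies the conclusion for large $j$, a contradiction. ∎

**Lemma 7.2.** *There are $\rho,\omega,\gamma\in(0,\frac12)$ and $C$ with the following property. Let $p\in K$, $0<r,\varepsilon\le\gamma$, and $P\in\mathcal P_k$ with $|P-\ell|_*\le\gamma$. Suppose that*
$$\|u_{p,r}-\tfrac12(P^+)^2\|_{L^\infty(B_1)}\le\varepsilon,\qquad\|\mathcal R_{p,r}(P)\|_{C^k(B_1)}\le\omega\varepsilon.\tag{7.3}$$
*Then there is $P'\in\mathcal P_k$ with $|P'-P|_*\le C\varepsilon$ such that (7.3) holds with $(r,\varepsilon,P)$ replaced by*
$$\big(\rho r,\ \rho^{k-1/2}\varepsilon,\ \rho^{-1}P'\circ\delta_\rho\big).$$

*Proof.* We choose $\rho,\sigma,\omega,\gamma$ in this order, with $\gamma\le\omega$ and with $\omega$ admissible for $\sigma$ in Lemma 7.1. The constants $C$ below do not depend on these choices.

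Let $q$ be given by Lemma 7.1. Write $\mathcal R=\mathcal R_{p,r}(P)$, and let $T\in\mathcal P_{k-1}$ be its Taylor polynomial at $0$ of weighted degree $k-1$. By Lemma 6.2 there is $q'\in\mathcal P_k$ with $\mathcal L(\ell q')=-T/\varepsilon$ and $|q'|_*\le C\omega$. Put
$$\bar q=q+q',\qquad P'=P+\varepsilon\bar q.$$

We have $|\frac12(P'^+)^2-\frac12(P^+)^2-\varepsilon P^+\bar q|\le\frac12\varepsilon^2\bar q^2$, and $\varepsilon,|P-\ell|_*\le\omega$. Hence
$$|u_{p,r}-\tfrac12(P'^+)^2|\le\varepsilon\big(C\rho^{k+2}+\sigma+C\omega\big)\quad\text{in }B_\rho.\tag{7.4}$$

For the residual,
$$\mathcal R_{p,r}(P')=\mathcal R+\varepsilon L_{p,r}(P\bar q)+\tfrac12\varepsilon^2L_{p,r}(\bar q^2)=\mathcal R-T+\varepsilon\,o(1).$$
Here $o(1)\to0$ in $C^k(B_1)$ as $\gamma\to0$, uniformly in the other data, by (F1) and because $\mathcal L(\ell\bar q)=-T/\varepsilon$.

Every derivative of order $k$ of $(\mathcal R-T)\circ\delta_\rho$ carries a factor at most $\rho^k$. Every derivative of lower order either vanishes at $0$ or carries such a factor. By Taylor's formula,
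$$\|\mathcal R_{p,r}(P')\circ\delta_\rho\|_{C^k(B_1)}\le\varepsilon\big(C\rho^k\omega+o(1)\big).\tag{7.5}$$

Choose $\rho$ with $C\rho^{1/2}\le\frac14$, and put $\sigma=\frac14\rho^{k+3/2}$. Choose $\omega$ with $C\omega\le\sigma$. Choose $\gamma$ so that $o(1)\le\frac12\omega\rho^{k-1/2}$. The right sides of (7.4) and (7.5) are then at most $\varepsilon\rho^{k+3/2}$ and $\omega\varepsilon\rho^{k-1/2}$. The lemma follows from the identities
$$u_{p,\rho r}=\rho^{-2}u_{p,r}\circ\delta_\rho,\qquad\mathcal R_{p,\rho r}(\rho^{-1}P'\circ\delta_\rho)=\mathcal R_{p,r}(P')\circ\delta_\rho.\qquad∎$$

**Proposition 7.3.** *Suppose $\frac12(\ell^+)^2$ is a blow-up at $p_0$. There are $r_0,C>0$ and a neighborhood of $p_0$, all depending on $k$, with the following property. For each $p\in\Gamma$ in that neighborhood there is $\Pi_p\in\mathcal P_k$ with $|\Pi_p|_*\le C$, $\Pi_p(0)=0$ and*
$$\Big|\frac{u\circ E_p}{f(p)}-\tfrac12(\Pi_p^+)^2\Big|\le C\|\xi\|^{k+3/2}\quad\text{in }B_{r_0}.\tag{7.6}$$
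*The part of $\Pi_p$ of weighted degree one is $e_p\cdot x$, with $|e_p|=1$ and $|e_p-e|\le\frac12$. In particular, $p$ is flat.*

*Proof.* Fix a small $\varepsilon_0\le\gamma$. As $r\to0$, $\mathcal R_{p,r}(\ell)\to0$ in $C^k(B_1)$ uniformly in $p$. So we can choose $r_0\le\gamma$ such that (7.3) holds at $p_0$ for $(r_0,\varepsilon_0,\ell)$ with strict inequalities. By continuity it holds at all nearby $p$.

Let such a $p$ lie in $\Gamma$. Iterate Lemma 7.2 with
$$r_j=\rho^jr_0,\qquad\varepsilon_j=\rho^{j(k-1/2)}\varepsilon_0,\qquad P_0=\ell,\qquad P_{j+1}=\rho^{-1}P_j'\circ\delta_\rho .$$
To continue the iteration we must check that $|P_j-\ell|_*\le\gamma$.

The map $P\mapsto\rho^{-1}P\circ\delta_\rho$ fixes $\ell$ and does not increase the norm of polynomials without constant term. Hence
$$|P_j-P_j(0)-\ell|_*\le C\sum_{i<j}\varepsilon_i\le C\varepsilon_0 .$$
Since $u_{p,r_j}(0)=0$, (7.3) gives $P_j(0)\le\sqrt{2\varepsilon_j}$. By Lemma 3.2 there is a point with $|\xi|\le C\sqrt{\varepsilon_j}$ and $u_{p,r_j}(\xi)\ge2\varepsilon_j$. There $P_j>0$, so $P_j(0)\ge-C\sqrt{\varepsilon_j}$. Thus $|P_j-\ell|_*\le C\sqrt{\varepsilon_0}\le\gamma$ if $\varepsilon_0$ is small.

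From now on constants may depend on $r_0$. Put $\Pi^j=r_jP_j\circ\delta_{1/r_j}$. Then
$$\Pi^{j+1}-\Pi^j=r_j(P_j'-P_j)\circ\delta_{1/r_j}.$$
Its coefficients of weighted degree $d\le k$ are $O(r_j^{k+1/2-d})$. So $\Pi^j$ converges to some $\Pi_p$ with bounded coefficients, $\Pi_p(0)=0$ and $|e_p-e|\le\gamma$.

On $B_{r_j}$ we have $|\Pi_p-\Pi^j|\le Cr_j^{k+1/2}$ and $|\Pi^j|\le Cr_j$. By (7.3), also $|u\circ E_p/f(p)-\frac12((\Pi^j)^+)^2|\le\varepsilon_jr_j^2$ there. These three bounds give (7.6).

Finally, (7.6) shows that $u_{p,r}\to\frac12((e_p\cdot x)^+)^2$. This limit solves (1.2) and $e_p\ne0$, so $|e_p|=1$. ∎

## 8. From intrinsic flatness to Euclidean smoothness

**Proposition 8.1.** *Near a flat point $p_0$, we have $u=\frac12(\phi^+)^2$ with $\phi$ smooth and $d\phi\ne0$.*

*Proof.* Fix an integer $M\ge2$ and apply Proposition 7.3 with $k=2sM$. For $p\in\Gamma$ near $p_0$ put
$$\phi_p=\sqrt{f(p)}\;\Pi_p\circ E_p^{-1}.$$
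These functions are smooth on a common neighborhood of $p_0$, with derivative bounds uniform in $p$. Since $\|E_p^{-1}z\|\le C|z-p|^{1/s}$, (7.6) gives the Euclidean estimate
$$|u(z)-\tfrac12(\phi_p^+(z))^2|\le C|z-p|^{2M}.\tag{8.1}$$
For $z$ near $p_0$ it follows that
$$u(z)=0\ \Rightarrow\ \phi_p(z)\le C|z-p|^M,\qquad z\in\overline{\{u>0\}}\ \Rightarrow\ \phi_p(z)\ge-C|z-p|^M.\tag{8.2}$$
The first implication is immediate. For the second, put $d=|z-p|$. Lemma 3.2 gives a point within distance $C_1d^M\le d$ of $z$ at which $u\ge c_0C_1^2d^{2M}$. If $C_1$ is large, (8.1) forces $\phi_p>0$ at that point, and the implication follows.

*The free boundary is smooth.* We have $\sum e_iX_i\phi_p(p)=\sqrt{f(p)}\,e\cdot e_p\ge\frac12\sqrt{f(p)}$. Choose Euclidean coordinates $(z',z_N)$ centered at $p_0$, with last axis along $\sum e_iX_i(p_0)$. Then $\partial_N\phi_p\ge c_1>0$ near $p_0$, for all $p\in\Gamma$ near $p_0$.

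Take a small cylinder around this axis whose radius is much smaller than its height. By (8.2) with $p=p_0$, $u$ is positive near its top and zero near its bottom. So each vertical segment meets $\Gamma$.

For $p,z\in\Gamma$ in the cylinder, (8.2) gives $|\phi_p(z)|\le C|z-p|^M$. Since $\phi_p(p)=0$ and $\partial_N\phi_p\ge c_1$, this implies $|z_N-p_N|\le C|z'-p'|$. Hence $\Gamma$ is a Lipschitz graph $z_N=g(z')$, and $\{u>0\}$ is the region above it.

By the implicit function theorem, $\{\phi_p=0\}$ is near $p$ the graph of a smooth function $g_p$, with uniform bounds. We have $|g(z')-g_p(z')|\le C|z'-p'|^M$. So at every point, $g$ is approximated to order $M$ by a polynomial of degree at most $M-1$, with uniform constants. By Campanato's characterization of Hölder spaces, $g\in C^{M-1}$.

The neighborhood obtained depends on $M$. However, the flat points form an open subset of $\Gamma$, and the argument applies at each of them with every $M$. So $\Gamma$ is $C^\infty$ near $p_0$.

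*The solution is smooth up to $\Gamma$.* Fix $j\ge1$ and take $M\ge sj(j+1)$. Let $z\in\{u>0\}$ be near $p_0$, let $p\in\Gamma$ be a nearest point, and put $d=|z-p|$.

For a small fixed $c_2$ we have $F_{z,c_2d}(B_1)\subset\{u>0\}$. Applying (F2) to $u\circ F_{z,c_2d}$ gives $|\nabla^{j+1}u(z)|\le Cd^{-s(j+1)}$. The same bound therefore holds on the Euclidean ball of radius $d/2$ about $z$.

On that ball, $w=u-\frac12\phi_p^2$ satisfies $|w|\le Cd^{2M}$ by (8.1) and (8.2). Interpolation on the ball of radius $\lambda=\frac12d^{s(j+1)}$ gives
$$|\nabla^jw(z)|\le C\big(\lambda^{-j}d^{2M}+\lambda d^{-s(j+1)}\big)\le C .$$
So each derivative of $u$ is bounded in $\{u>0\}$ near each flat point. Hence $u$ is smooth up to $\Gamma$ from the positive side.

By (8.1), at $p\in\Gamma$ we have $u=\partial_Nu=0$ and $\partial_N^2u=(\partial_N\phi_p(p))^2>0$. Therefore $u=\frac12a\,(z_N-g(z'))^2$ above the graph, where $a$ extends smoothly and is positive near $p_0$. Take $\phi=\sqrt a\,(z_N-g(z'))$. ∎

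**Proof of Theorem A.** We prove it at the arbitrary point $\bar p$. The first assertion follows from Lemma 4.2 and Proposition 5.1 at $(\bar p,0)$.

Suppose $(\bar p,0)$ is not flat. By Proposition 5.2, all limits have the form in (S). Their zero sets in $\{t>0\}$ have measure zero, so uniform convergence gives $\vartheta(\bar p,r)\to0$.

Suppose $(\bar p,0)$ is flat, and take $\phi$ from Proposition 8.1. Where $\phi>0$ it equals $\sqrt{2u}$, which does not depend on the added variables. So its derivatives in those variables vanish at $(\bar p,0)$. Hence the restriction of $\phi$ to $\mathbb R^n\times\{0\}$ has nonzero differential at $\bar p$, and $u=\frac12(\phi^+)^2$ in the original space.

Letting $\phi\downarrow0$ in the equation $L(\phi^2/2)=f$ gives $\sum(X_i\phi)^2=f$ on $\{\phi=0\}$. Finally,
$$r^{-1}\phi\Big(\exp\Big(r\sum x_iX_i+r^2tX_0\Big)\bar p\Big)\longrightarrow\sum x_iX_i\phi(\bar p)$$
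locally uniformly. The limit is a nonzero linear function of $x$, so $\vartheta(\bar p,r)\to\frac12$. The two limits of $\vartheta$ differ, so (R) and (S) exclude each other. ∎

**Proof of Corollary C.** As in the flatness lemma [JKO, Lemma 2.1],
$$\exp\Big(r\sum x_iX_i+r^2tX_0\Big)p=p+r\sum x_iX_i(p)+O(r^2).$$
For $x$ in a suitable small ball inside $\{|x|<1\}$, for $0<t<1$ and for small $r$, this point lies in the cone. So $\liminf\vartheta(p,r)>0$, which excludes (S). ∎

## 9. Carnot groups: proof of Theorem B

Here $X_0=0$ and $c=0$. Among the brackets $X_\alpha$ choose a basis of the Lie algebra of the Carnot group that contains $X_1,\dots,X_m$. The restriction of $u_{p,r}$ to the corresponding coordinate subspace is the usual rescaling $u(p\,\delta_r\cdot)/(f(p)r^2)$. In particular, Lemma 4.1 gives, locally,
$$u(p')\le C\big(u(p)+d_{CC}(p,p')^2\big).\tag{9.1}$$

**Part 1.** Since $X_0=0$, blow-ups do not depend on $t$. In case (S), every limit of the usual rescalings is therefore $\frac12x\cdot Sx$ with $\operatorname{tr}S=1$. Its zero set is null, so the density is $0$.

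In case (R), $r^{-1}\phi(p\,\delta_r\cdot)$ tends to a nonzero linear function of $x$. The unit ball is invariant under inversion, which preserves measure and changes the sign of $x$. So the density is $\frac12$.

**Part 2.** Let $W_H^{1,2}$ be the horizontal Sobolev space. Let $\mathcal M$ be the set of $g\in W^{1,2}_{H,\rm loc}$ for which $\Delta_Hg$ is a Radon measure. It is closed under multiplication by smooth functions. We first show that $X_iu\in\mathcal M$.

Caccioppoli's inequality for left mollifications gives $u\in W^{1,2}_{H,\rm loc}$. Let $Z$ be any element of the Lie algebra, and put $w=D_\tau u$. As in Section 5, and because $|D_\tau f|\le C\tau$,
$$(\operatorname{sgn}w)\,\Delta_Hw\ge|\Delta_Hw|-C\tau .$$
For $D'\Subset D\Subset\Omega$, Caccioppoli's and Kato's inequalities give
$$\|\nabla_Hw\|_{L^2(D')}+\|\Delta_Hw\|_{L^1(D')}\le C\big(\|w\|_{L^2(D)}+\tau\big).\tag{9.2}$$
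By [Hör], $W^{1,2}_{H,\rm loc}$ embeds continuously in the Euclidean Sobolev space $H^\theta_{\rm loc}$ for some $\theta\in(0,1)$, which we may take irrational. Hence
$$\|D_\tau^2u\|_{L^2(D')}\le C\tau^\theta\big(\|D_\tau u\|_{L^2(D)}+\tau\big).$$
Lemma 3.3 gives $\|D_\tau u\|_{L^2}\le C\tau$ locally. Divide (9.2) by $\tau$ and let $\tau\to0$. This shows that every right-invariant derivative of $u$ lies in $\mathcal M$. Each $X_i$ is a combination of right-invariant fields with smooth coefficients, so $X_iu\in\mathcal M$.

We now follow Caffarelli's truncation argument [C81]. Let $g_j$ be left mollifications of $X_iu$, let $T_\varepsilon$ be truncation at the levels $\pm\varepsilon$, and let $\zeta\ge0$ be a cutoff. Then
$$\int_{\{|g_j|<\varepsilon\}}\zeta|\nabla_Hg_j|^2=-\int T_\varepsilon(g_j)\big(\zeta\Delta_Hg_j+\nabla_H\zeta\cdot\nabla_Hg_j\big)\le C\varepsilon .$$
In $\{u>0\}$ the $g_j$ converge smoothly to $X_iu$, and $\sum_iX_i(X_iu)=f>0$. By Fatou's lemma and summation over $i$,
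$$|D\cap\{u>0\}\cap\{|\nabla_Hu|<\varepsilon\}|\le C_D\,\varepsilon\qquad\text{for }D\Subset\Omega.\tag{9.3}$$

Let $p$ lie in a fixed compact subset of $\Gamma$, and let $r$ be small. Lemma 3.2, applied to $r^{-2}u(p\,\delta_r\cdot)$, gives $p'\in B(p,r/2)$ with $u(p')\ge c_0r^2$. By (9.1), $0<u\le Cr^2$ on $B(p',2c_1r)$ for a small fixed $c_1$. The rescaled interior estimate for $\Delta_H$ then gives $|\nabla_Hu|\le Cr$ on $B(p',c_1r)$.

So each ball $B(p,r)$ contains a portion of measure at least $c_2r^Q$ of the set in (9.3), with $\varepsilon=2Cr$. A disjoint family of such balls therefore has at most $Cr^{1-Q}$ members. Doubling the radii of a maximal family covers the compact set. Letting $r\to0$ proves Part 2. ∎
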